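# Stability of Relatively Hyperbolic Groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a group that is hyperbolic relative to stable subgroups is stable. Torsion is allowed, and the peripheral subgroups need not be finitely generated or equationally Noetherian. The theorem follows from a local-to-global principle for groups that act acylindrically on a hyperbolic Cayley graph.

Z. Sela proved that free groups and torsion-free hyperbolic groups are stable [Se1], and that a free product of two stable groups is stable [Se2]. This paper proves a common generalization. *If $G$ is hyperbolic relative to $P_1,\dots,P_n$, then the structure $(G,P_1,\dots,P_n)$ is stable if and only if every $P_i$ is a stable group* (Theorem 5.3). Besides all hyperbolic groups, this covers limit groups, toral relatively hyperbolic groups, lattices in $SO(n,1)$, and finite graphs of stable groups with finite edge groups.

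The proof uses less than relative hyperbolicity. Suppose that $G$ acts acylindrically on a hyperbolic Cayley graph with a possibly infinite generating set $S$. Under a condition on finite subgroups, vacuous in the torsion-free case, we show that $(G,S)$ is stable exactly when the set $S$, equipped with the relations $s_1\cdots s_k=1$, is stable (Theorem 5.2). The condition on finite subgroups cannot be omitted.

We do not use the quantifier elimination on which [Se1] and [Se2] rest. Section 1 describes the real trees that appear at the various scales of a nonstandard extension of $G$. Section 2 introduces *closed* subgroups of this extension, which contain all the long overlaps between their elements, and shows how to glue them. We then prove that closed subgroups are elementary, at a single scale in section 3 and in general in section 4. In section 5 we place two terms of an indiscernible sequence in a closed subgroup that has an automorphism exchanging them.

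Several ideas are borrowed. Limit trees and the shortening argument are used as in the work of Rips and Sela [RS]. Our free arcs are a form of Merzlyakov's small cancellation words [Me], which André and Fruchter adapted to acylindrically hyperbolic groups [AF]. The triangle count in section 4 follows Dunwoody [Du] and Delzant [De]. The treatment of indiscernibles resembles that of pseudo-Cauchy sequences in valued fields. The structure theorems for real trees that we need are stated in section 3.

## §1. Scales and Limit Trees

Let $S=S^{-1}\ni1$ generate $G$. We assume that $(G,S)$ is *admissible*: the Cayley graph is hyperbolic, $G$ acts on it acylindrically, and the following holds.

**(T)** For all $k,r$ there is $R$ such that any two conjugate $k$-tuples that enumerate finite subgroups of the ball of radius $r$ are conjugate by an element of length at most $R$.

Let $\mathcal L$ be the language of groups with a predicate for $S$ and any countable set of further relations on $S$. Expand $G$ by a sort for the ring $\mathbb Z$, the word length, the power map, the set of loxodromic elements, and Skolem functions. Fix a large special model $M$ of this theory, so that $M$ and its relativized reducts are $\aleph_1$-saturated and strongly $\aleph_1$-homogeneous. We also write $M$ for its group, and ${}^*\mathbb Z$ for its integers. "Definable" and $N\prec M$ refer to the expanded language, while "formula" means $\mathcal L$-formula. The length of a tuple is the largest length of its entries.

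Write $t=O(s)$ if $t\le k(s+1)$ for a standard $k$, and $t\ll s$ if $s\ne O(t)$. An element $g$ has *scale* $s$ if $|g|=O(s)$ and $s=O(|g|)$. For $A\le M$ put
$$A_s=\{a\in A:|a|=O(s)\},\qquad A_{<s}=\{a\in A:|a|\ll s\}.$$
So $M_0$ is the group of bounded elements. A *cut subgroup* is a subgroup $W$ that contains $M_{|g|}$ whenever it contains $g$.

For infinite $s$ let $|g|_s$ be the standard part of $|g|/s$. Then $Y_s=M_s/M_{<s}$ is a real tree with base point $o$, on which $M_s$ acts transitively. Let $Y_s(A)$ be the convex hull of $A_so$. Arcs are non-degenerate, and two subtrees *overlap* if they share an arc.

We recall some standard facts on acylindrical actions (see [Bo, §2], [DGO, §6], [Os2, §6]). They are uniform, so they hold in $M$. Translation lengths of loxodromic elements are bounded away from $0$. There is a standard $\nu$ such that the maximal elementary subgroup containing a loxodromic element $c$ is
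$$E(c)=\{g:gc^\nu g^{-1}=c^{\pm\nu}\}.$$
The letter $E$ always denotes such a group. It is self-normalizing, and has a normal subgroup of order at most $\nu$ with quotient ${}^*\mathbb Z$ or ${}^*\mathbb Z\rtimes\mathbb Z/2$. Its $\nu$-th powers form a copy of ${}^*\mathbb Z$, which each element of $E$ centralizes or inverts. Let $\tau(E)$ be its least positive translation length, rounded up, and put $\tau(M_0)=1$. Distinct groups $E,E'$ share at most $\nu$ elements, and their axes fellow travel for a distance $O(\tau(E)+\tau(E'))$.

We call $E$ *based* if it is generated, in the nonstandard sense, by elements of length $O(\tau)$, where $\tau=\tau(E)$. Then $E_\tau$ is an ordinary virtually cyclic group. Every $E$ has a based conjugate. A *periodic line* in $Y_s$ is a translate of $E_so$, where $E$ is based and $\tau(E)\ll s$. An arc is *periodic* if it lies in a periodic line.

**Lemma 1.1.**

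1. *Distinct periodic lines do not overlap. The stabilizer of the line $E_so$ is $E_s$, and this line is the fixed set of every loxodromic element of $E_{<s}$.*
2. *The pointwise stabilizer of a non-periodic arc $I$ has order at most $\nu$. For any arc $J$, only finitely many $g\in M_s$ satisfy $I\subset gJ$.*
3. *Let each of $K,K'$ be $M_0$ or a based $E$. If both are of the second kind, assume $K\ne aK'a^{-1}$. Then $|k|,|k'|=O(|a|+|kak'|+\tau(K)+\tau(K'))$ for all $k\in K$, $k'\in K'$.*

*Proof.* Part (1) follows from the facts above. For (2), represent $I$ by a geodesic of $M$. An element that fixes $I$, or shifts it slightly along itself, translates this geodesic away from its ends, up to a uniformly bounded error. By acylindricity boundedly many elements translate it by less than a given constant, and we enlarge $\nu$ accordingly. The others are loxodromic with axes that follow the geodesic, so they lie in a single $E$. If one of them fixes $I$, or if they shift $I$ by arbitrarily small amounts, then $\tau(E)\ll s$ and $I$ is periodic. Infinitely many $g$ with $I\subset gJ$ would give one of these two situations, through the quotients $g'g^{-1}$.

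If (3) failed, then at the scale of $\max(|k|,|k'|)$ an arc of one periodic line would lie in a different one, or in a point. ∎

A finite tuple $u$ is *tight* if $|u|=O(|g^{-1}ug|)$ for all $g\in M$. By Serre's lemma, an unbounded tuple is tight exactly when it fixes no point of $Y_{|u|}$. Every $u$ has a tight conjugate $g^{-1}ug$ with $|g|\le|u|$. Indeed, choose $g$ to minimize $|g^{-1}ug|+|g|$. If this conjugate had a fixed point, it would have one at distance $1/2$ from $o$, and moving there would decrease the sum.

Let $E$ be based. It acts on ${}^*\mathbb Z$ by isometries, so that $E_\tau$ preserves $\mathbb Z$ and some $c\in E_\tau$ acts as $+1$. Put $\lambda(e)=e\cdot0$. Let $V\subset{}^*\mathbb Z$ be the $\mathbb Q$-vector space of numbers divisible by every standard positive integer. Suppose that $K=E\cap W\supset E_\tau$ for a cut subgroup $W$, that $\mu:\lambda(K)\to V\cap\lambda(K)$ is additive, and that $1+\mu$ is bijective. Then
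$$\theta_\mu(e)=c^{\mu(\lambda(e))}e$$
is an automorphism of $K$.

**Lemma 1.2.** *Suppose also that $\tau\ll s$ and $M_s\subset W$. Let $E_\tau\le C\le K$, where $C$ has no element of scale $s$. For each real $\varepsilon>0$, some automorphism of $K$ fixes $C$ and $K_{<s}$ pointwise and multiplies $|\cdot|_s$ on $K_s$ by $\varepsilon$.*

*Proof.* Signed length is a homomorphism $\ell:\lambda(K_s)\to\mathbb R$ with kernel $\lambda(K_{<s})$. It has a $\mathbb Q$-linear section $\iota$ with values in $V$. Extend $\ell$ to $\lambda(K)$ so that it vanishes on $\lambda(C)$, and take $\mu=(\varepsilon-1)\iota\ell$. ∎

An arc $J$ is *free* if every $g$ for which $gJ$ overlaps $J$ fixes $J$ pointwise.

**Lemma 1.3.** *Let $F$ be the pointwise stabilizer of a non-periodic arc of $Y_s$, conjugated so that it fixes $o$. Let $C$ be its centralizer.*

1. *$C_s$ is transitive on $\operatorname{Fix}(F)$.*
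2. *Given a real $l>0$ and countably many arcs, there is $w\in C_s$ with $|w|_s=l$ such that $[o,wo]$ is free, has stabilizer $F$, and overlaps no translate of the given arcs.*

*Proof.* If $F$ fixes $xo$, then $F$ and $x^{-1}Fx$ lie in $M_{<s}$. Tight conjugates of finite groups are bounded. So by (T), conjugation by $x$ agrees on $F$ with conjugation by some $\gamma\in M_{<s}$. Then $x\gamma^{-1}\in C$, which proves (1).

Take $g,g'\in C_s$ with $go\ne o$ close to $o$, and with $g'o$ the midpoint of $[o,go]$. If both are elliptic, their fixed sets are disjoint, so one of $g,g',gg'$ is hyperbolic. Hence a shortest loxodromic element $c\in C$ lies in $M_{<s}$.

Let $F'$ be the intersection of the $C_{<s}$-conjugates of $E(c)$. It is a finite intersection $E_1\cap\dots\cap E_m$ of distinct conjugates, so it is definable. By overspill it is normalized by the elements of $C$ of length at most $\varepsilon s$, for some standard $\varepsilon>0$. These generate $C_s$ by (1). If $m=1$, then $\operatorname{Fix}(F)$ would lie in a periodic line. So $m\ge2$ and $F'$ fixes $o$. Thus $F'$ fixes all of $\operatorname{Fix}(F)$, and $F'=F$.

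Let $c_j\in E_j$ be the corresponding conjugates of $c$. Consider $w=c_1^{n_1}c_2^{n_2}\cdots$, with the $c_j$ repeated cyclically and with exponents in $V$. The arc $[o,wo]$ is a concatenation of maximal periodic subarcs. Choose their lengths smaller than $\varepsilon$, with sum $l$, pairwise distinct, and distinct from the lengths of the maximal periodic subarcs of the given arcs. Then no translate of a given arc overlaps $[o,wo]$ along length $(m+3)\varepsilon$.

An element that produces a self-overlap of that length fixes $m$ consecutive subarcs. Since $c_j^{n_j}$ centralizes the orientation-preserving part of $E_j$, this element, conjugated by a prefix of $w$, lies in every $E_j$. So it lies in $F$. Saturation, as $\varepsilon\to0$, gives (2). ∎

## §2. Closed Subgroups

**Definition 2.1.** A subgroup $A\supset M_0$ is *closed* if:

- **(C1)** whenever $s$ is infinite, $g\in M_s$, and $gY_s(A)$ overlaps $Y_s(A)$, we have $g\in A$;
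- **(C2)** every finite tuple $u$ in $A$ has a tight conjugate by an element of $A$ of length $O(|u|)$.

Cut subgroups are closed. A *period* of a closed group $A$ is a based $E$ such that $A\cap E\not\subset E_\tau$. By (C1), $A\cap E$ is then the intersection of $E$ with a cut subgroup.

If a periodic line overlaps $Y_s(A)$, then its stabilizer lies in $A$. By (C2), the line is $aE_so$ for some $a\in A_s$ and some period $E$, so all its points lie in $A_so$. Two conjugate periods are conjugate by an element of $A$ of length $O(\tau)$, since a conjugator of that length is bounded or matches their axes in $Y_\tau(A)$.

**Lemma 2.2.** *Let $D\supset M_0$ satisfy (C1) and be a tree product of subgroups. Suppose that each $D_s$ is generated by its intersections with the vertex groups, and that every element not conjugate into a vertex group is loxodromic and has a tight conjugate in $D$. Then every finite tuple $u$ in $D$ can be conjugated, by an element of $D$ of length $O(|u|)$, to a tight tuple or into a vertex group.*

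*Proof.* If all elements of $\langle u\rangle$ are elliptic in the Bass–Serre tree, then $u$ fixes a vertex of the subtree formed by the $D_{|u|}$-translates of the fundamental domain.

Otherwise take a loxodromic $g\in\langle u\rangle$ and $p\in D$ with $p^{-1}gp$ tight. Every $x\in M$ is within $O(|x^{-1}gx|)$ of a point $g^{\nu n}p$, with $n\in{}^*\mathbb Z$. If $|u|\ll|p|$, then in $Y_{|p|}$ the arc $[o,po]$ lies on the line of $g$. In that case $E(g)_{|p|}\subset D$, and we can replace $p$ by some $g^{\nu n}p$ of length $O(|u|)$. So, after conjugating, we may assume that $p=1$.

Let $x^{-1}ux$ be tight, with $x\in M$ and $s=|x|\le|u|$. If $s=O(|x^{-1}ux|)$, then $u$ is tight. Otherwise, in $Y_s$, the tuple $u$ fixes $xo$ and $[o,xo]$ lies on the line of $g$. Moreover some $g^{\nu n}\in M_s$ conjugates $u$ to a tight tuple. If an entry of $u$ moves $o$, the line overlaps $Y_s(D)$, and $g^{\nu n}\in D$. If not, $u$ fixes an arc of the line and commutes with $g^{\nu n}$, so it is already tight. ∎

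**Lemma 2.3.** *Let $A,B$ be closed and $W$ a cut subgroup, with $A\cap W\subset B\subset W$. Then $D=\langle A,B\rangle$ is closed, $D=A*_{A\cap W}B$, and $D_s=\langle A_s,B_s\rangle$ for all $s$.*

*Proof.* Consider $z_1a_1\cdots a_{m-1}z_m$ with $z_i\in B\setminus A$ and $a_i\in A\setminus W$. We show by induction on $m$ that it is not in $A$. For $m>1$ let $s=\max|a_i|$. The letters of scale $s$ are separated by shorter words of the same form, which lie in $M_{<s}\setminus A$. By (C1) the word traces a geodesic of positive length in $Y_s$, whose first side does not overlap $Y_s(A)$. So it is not in $A$.

The same argument shows that a reduced word with a letter outside $W$ has the scale $s$ of its longest letter. If it is cyclically reduced, with at least two letters, it is hyperbolic in $Y_s$. This gives the amalgam and the description of $D_s$. When $M_s\not\subset W$, each arc of $Y_s(D)$ is covered by finitely many $D_s$-translates of $Y_s(A)$. This gives (C1), and Lemma 2.2 gives (C2). ∎

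For compactness arguments we need to describe closed subgroups by countable data.

**Definition 2.4.** Let $A\le M$ be countable. Let $\mathcal K$ be a countable family consisting of $M_0$ and of groups $K=E\cap W$, where the $E$ are based and pairwise non-conjugate, the $W$ are cut subgroups, and $E_\tau\subset A\cap E\subset K$. Put $\tau(K)=\tau(E)$.

For $\tau(K)\ll s$ and $a\in A_s$, the *trace* $aK_so$ is a point or a periodic line. Let $T_s(A)$ be the union of $Y_s(A)$ and these traces. We call $(A,\mathcal K)$ a *frame* if:

- **(F1)** every periodic line that overlaps $T_s(A)$ is a trace, and $g\in A$ whenever $g\in M_s$ and $T_s(A)\cap gT_s(A)$ contains a non-periodic arc;
- **(F2)** for $K,K'\in\mathcal K$ and $a\in A$, some $a'\in(A\cap K)a(A\cap K')$ satisfies $|a'|=O(|x|+\tau(K)+\tau(K'))$ for all $x\in KaK'$;
- **(F3)** $A$ satisfies (C2).

Two frames $(A^1,\mathcal K^1)$ and $(A^2,\mathcal K^2)$ are *joined* if their intersection $(A^0,\mathcal K^0)$ is a frame, the groups $E$ underlying the members of $\mathcal K^1\cup\mathcal K^2$ are pairwise non-conjugate, and:

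- **(J1)** if $T_s(A^1)\cap gT_s(A^2)$ contains a non-periodic arc, then $g\in A^1A^2$;
- **(J2)** $K\cap A^1A^2=(K\cap A^1)(K\cap A^2)$ for $K\in\mathcal K^0$;
- **(J3)** for $a\in A^1_s$ and $a'\in A^2_s$, the median of $o,ao,a'o$ lies in $A^0_so$;
- **(J4)** for $a\in A^\alpha$ and $C\in\mathcal K^\alpha\cup\{A^0\}$, either $a\in A^0KC$ with $K\in\mathcal K^0$ and $C\in\{K,A^0\}$, or some $p\in A^0$ satisfies
$$d(p,x)=O(d(x,x')+\tau(C))\quad\text{for all }x\in A^0,\ x'\in a(C\cap A^\alpha).$$

Here $\tau(A^0)=1$. For $C=M_0$ the first alternative in (J4) implies the second. By Lemma 1.1(3), the condition on $a'$ in (F2) says that either $|a'|=O(\tau(K)+\tau(K'))$, or the traces $K_so$ and $a'K'_so$ are disjoint at $s=|a'|$.

**Proposition 2.5.** *Take one frame, or two joined frames. Let $D$ be generated by the groups $A^\alpha$ and the members of the families $\mathcal K^\alpha$. Then $D$ is closed, and each $D_s$ is generated by its intersections with these groups. Moreover, $D$ is presented by these groups, with only $A^0$ and the subgroups $A^\alpha\cap K$ $(K\in\mathcal K^\alpha)$ amalgamated.*

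We call $D$ the *closure* of the frame or frames.

*Proof.* Let $\widetilde D$ be the abstract group with this presentation.

*Step 1: a relation with four letters.* Let $K,K'\in\mathcal K^\alpha\cap\mathcal K^\beta$. Suppose that $k=ak'a'$ with $k\in K$, $k'\in K'$, $a\in A^\alpha$, $a'\in A^\beta$, and $K\ne aK'$. We claim that $k\in A^\alpha A^\beta$.

Suppose not. Shorten $a$ and $a'$ by (F2), adjusting $k$ and $k'$. By Lemma 1.1(3) this does not raise the scale. Let $s$ be the largest of the four lengths. Since $k,k'\notin A^\alpha$ and $K\ne aK'$, we have $\tau(K),\tau(K')\ll s$. The tree $T=T_s(A^\alpha)\cap kT_s(A^\beta)$ contains both $K_so$ and $aK'_so$, so it is non-degenerate. By (F1) and (J1) it is a periodic line.

If one of the two traces were a line, the other would be a point on it. Then $a$, $a'$ and one of $k,k'$ would lie in $M_{<s}$, and so would the fourth letter. Thus neither $K$ nor $K'$ has elements of scale $s$. But the line $T$ yields a second relation $k=a''k''a'''$ of the same kind, with letters in $M_s$, in which the group $K''$ has elements of scale $s$. The argument just given, applied to that relation, is contradictory. This proves the claim.

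*Step 2: minimal words.* A *word* is $a_0k_1a_1\cdots k_ma_m$, where $a_i\in A^{\alpha_i}$ and each junction $k_i$ is of one of two kinds. A *bridge* is an element of a specified group $C_i\in\mathcal K^{\alpha_{i-1}}\cap\mathcal K^{\alpha_i}$. A *direct* junction has $k_i=1$, $\alpha_{i-1}\ne\alpha_i$, and $C_i=A^0$. Cyclic words are defined likewise. We may *slide* a common element from a letter $a_i$ into an adjacent bridge, or across a direct junction.

The complexity is the pair ($m$, number of bridges). Consider a word of least complexity of one of these types:

- (a) a word that represents a given element of $D$;
- (b) a cyclic word that represents a given conjugacy class of $D$ which meets no $A^\alpha$ and no $K$;
- (c) a cyclic word that is trivial in $D$ but not in $\widetilde D$.

By (J2), no bridge lies in $A^{\alpha_{i-1}}A^{\alpha_i}$. No letter $a_i$ lies in $C_iKC_{i+1}$ with $C_i,C_{i+1}\in\{K,A^0\}$, where $K\in\mathcal K^0$ if either junction is direct, since the two junctions could then be merged. In case (c) these remarks and Step 1 give $m\ge3$.

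Normalize the word. First slide each direct junction to the point $p$ of (J4) for the next letter and the next junction, using $C=M_0$ at the end of the word. Then shorten each $a_i$ by (F2), sliding into the adjacent bridges. Let $s$ be the largest length of a letter. In cases (b) and (c) it is infinite, since otherwise the word lies in $M_0$. Assume that it is infinite in case (a) too. Then $\tau(C_i)\ll s$ for all $i$.

The word traces a path in $Y_s$, which we continue periodically in case (b). The side $a_i$ lies in a translate $T_i$ of $T_s(A^{\alpha_i})$. Let $L_i$ be the trace of the $i$-th bridge, or just the vertex at a direct junction or an end of the word. By Step 1, $T_{i-1}\cap T_i=L_i$ at a bridge.

If $T_i$ and $T_j$ overlap, the subword between them equals a word with at most one junction. By minimality this cannot happen for non-adjacent $i,j$. In case (b) we assert this for $2\le|i-j|\le m$. In case (c) adjacency is cyclic, and an overlap would split the relation into two of smaller complexity.

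It follows that a bridge overlaps no side except the two adjacent letters $a_i$, within one period in case (b). Two situations need a separate remark. In case (b), an overlap of $k_i$ with $k_{i+m}$ would conjugate the element into $C_i$. In case (c) with $m=3$, an overlap with the opposite side would make the coset of $C_i$ meet all three cosets of the groups $A^{\alpha_j}$. The relation would then follow from one in $C_i$ and three with two junctions each.

*Step 3: no cancellation.* We claim that the path is not closed in cases (a) and (c), and that the element is hyperbolic in case (b). Suppose otherwise. In case (b) the path then meets the fixed set of the element, so one period of it is closed. In every case each side is covered, up to finitely many points, by the other sides.

Use (J3) to slide the direct junctions, one at a time, until the two sides at each of them do not overlap. By Step 2, each side $a_i$ now lies in $L_i\cup L_{i+1}$, so these two sets meet. By (F2) and (J4), each new direct vertex is at distance $\ll s$ from the normalized one. So nothing has moved in $Y_s$, and $L_i$ meets $L_{i+1}$ for the normalized word as well. Hence all $a_i$ lie in $M_{<s}$. Some bridge is then non-degenerate and overlaps no other side, a contradiction.

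Thus case (c) does not occur, and $\widetilde D=D$. Case (a) gives the generators of $D_s$. So each arc of $Y_s(D)$ is covered by finitely many $D_s$-translates of the trees $T_s(A^\alpha)$, and (C1) follows from (F1) and (J1).

*Step 4: (C2).* For one frame, $D$ is the tree product with center $A$ and leaves $K$. For two frames it is the tree product in which $A^1,A^2$ are attached to the closure of $A^0$, and each $K\in\mathcal K^\alpha\setminus\mathcal K^0$ is attached to $A^\alpha$. Indeed, the defining relations of $\widetilde D$ hold in that product.

By case (b), Lemma 2.2 reduces (C2) to tuples in a vertex group. Tuples in $M_0$ are tight. A tuple $u$ in $K\ne M_0$ can be conjugated by an element of $K_{|u|}$ so that one of its reflections, if it has any, lies in $E_\tau$. It is then tight or contained in $E_\tau\subset A^\alpha$. Now (F3) finishes the case of one frame, and that case deals with the closure of $A^0$. ∎

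**Lemma 2.6.** *Let $B$ be closed and $N\prec(M,B)$ countable. From each conjugacy class of periods of $B$ that has a member defined over $N$, choose such a member $E$, and a group $K=E\cap W$ between $E\cap B\cap N$ and $E\cap B$. With these groups and $M_0$, the group $B\cap N$ is a frame whose closure lies in $B$.*

*Proof.* Put $A=B\cap N$. Condition (F3) follows by elementarity. The group of a periodic line that overlaps $Y_s(A)$ belongs to a finite family defined over $N$, by the bound on fellow traveling. So the line is a trace, by elementarity and the remarks after Definition 2.1.

Suppose that $T_s(A)\cap gT_s(A)$ contains a non-periodic arc. Then $g\in B$ by (C1). If $s$ is a scale of $N$, then $T_s(A)=Y_s(A)$, and Lemma 1.1(2) puts $g$ in a finite set defined over $N$. Otherwise $T_s(A)$ is a union of lines through $o$, and $g$ carries two of them to two of them. This again leaves finitely many possibilities. So $g\in N$, and (F1) holds.

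For (F2) we may assume $K\ne aK'$. Suppose that the traces meet at $s=|a|$, with $\tau(K),\tau(K')\ll s$. If both are lines, take a shortest element of $EaE'$ in $N$. By Lemma 1.1(3) it lies in $(A\cap K)a(A\cap K')$. If only one is a line, minimize on that side alone. Should the traces meet again at the new scale, both are then lines. ∎

We call a closed group *separable* if it is the closure of such a frame, with the smallest choice of each $K$. Every finite subset of a closed group lies in a separable closed subgroup of it. A separable group $A$ is a countable union of definable sets, and $Y_s(A)$ is covered by translates of countably many arcs and periodic lines. It is the closure of $A\cap N$ for all sufficiently large countable $N\prec(M,A)$. We call these the *frames of* $A$.

**Lemma 2.7.** *Let $(A,\mathcal K)$ be a frame and $f:A\to M$ a homomorphism that fixes every $A\cap K$ pointwise. Suppose that $|f(a)|/|a|$ has standard part $1$ for all unbounded $a$, and that $(fA,\mathcal K)$ satisfies (F1). Then $(fA,\mathcal K)$ is a frame, and $f$ extends to an isomorphism of closures that fixes every $K$ pointwise.*

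*Proof.* The map $f$ is injective and preserves membership in each $E$, so $fA\cap E=A\cap E$ and $fA\cap K=A\cap K$. It induces equivariant isometries $Y_s(A)\to Y_s(fA)$. Tightness and disjointness of traces can be read from these trees, so (F2) and (F3) are preserved. Apply Proposition 2.5. ∎

## §3. The Case of a Single Scale

Fix an infinite $s$. A *floor* is a closed subgroup between $M_{<s}$ and $M_s$. We show that floors are elementary, using the following known results.

**(R1)** ([Gu, Proposition 4.3], extending a theorem of Sela.) Let a finitely generated group act minimally on a real tree with trivial arc stabilizers, and be freely indecomposable relative to finitely many elliptic subgroups. Then the tree is a graph of actions whose non-degenerate vertex actions are axial (a line with dense orbits) or of surface type (dual to an arational measured foliation on a compact 2-orbifold).

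**(R2)** ([Ho, Theorem 5.3].) Let a countable group $H_1*\dots*H_k*F_m$ act minimally on a real tree $Z$, with trivial arc stabilizers and with each $H_i$ elliptic. Then the length function of $Z$ is a limit of length functions of simplicial trees that have trivial edge stabilizers, in which each $H_i$ is elliptic, and that admit equivariant 1-Lipschitz maps to $Z$.

**(R3)** In an action of surface type, the orbifold group is freely indecomposable relative to finitely many point stabilizers, and its finitely generated subgroups of infinite index have discrete orbits (by [Sc]). Let $H$ be a finite-by-orbifold group acting in this way. Given a point $y$, a finite subset of $H$ and $\varepsilon>0$, there is an automorphism of $H$ that restricts to a conjugation on each point stabilizer and makes the given elements move $y$ by less than $\varepsilon$ ([RS, §5], [WR, §4]).

**(R4)** (Imanishi's theorem, [GLP, Theorem 3.1].) Given finitely many partial isometries of a finite tree, one can remove finitely many points, including any prescribed ones, so that the remaining open intervals fall into invariant families of two kinds. In a family of the first kind every orbit meets each interval exactly once. In a family of the second kind every orbit is dense.

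A *piece* is a non-degenerate subtree $Z\subset Y_s$ that overlaps none of its other translates. Periodic lines and free arcs are pieces. So is $Y_s(A)$ for closed $A$, if it is non-degenerate, and its stabilizer is $A_s$.

An $H$-invariant subtree is *indecomposable* [Gu] if for any two of its arcs $I,J$, the arc $J$ is covered by a finite chain of $H$-translates of $I$ in which consecutive members overlap. Periodic lines and trees of surface type are indecomposable. Following such chains shows two things. First, an indecomposable tree that overlaps a piece lies in it. Second, if it does not lie in a periodic line, all its arcs have the same finite stabilizer $F$ in $M_s$. In that case we always enlarge $H$ to contain $F$. If $H$ is finitely generated and the action of $H/F$ is of surface type, we speak of a *surface tree*.

**Lemma 3.1.** *Every surface tree lies in a surface tree that is a piece, and whose group is its full stabilizer.*

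*Proof.* Let $Z$ be a surface tree with group $Q$, and let $gZ$ share an arc $I$ with $Z$. Put $H=\langle Q,g\rangle$. The tree $HZ$ is indecomposable. Work modulo $F$.

Suppose that $H$ splits freely relative to the point stabilizers of $Q$. Then $Q$ and $gQg^{-1}$ fix distinct vertices of the splitting, so they generate their free product. By indecomposability each of them contains finitely many non-trivial elements such that every $x\in I$ is sent into $I$ by at least two of these. If $x$ has trivial stabilizer, alternating products of length $k$ give $2^k$ distinct points of $I$. But finitely many maps $x\mapsto\pm x+l$ give only polynomially many points. So there is no such splitting.

By (R1), $HZ$ is a surface tree, and by (R3), $Q$ has finite index in $H$. Euler characteristics of hyperbolic 2-orbifolds are bounded away from $0$, so this enlargement can be repeated only finitely often. ∎

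A *marked family* $\mathcal R$ is an $M_s$-invariant family of pairwise non-overlapping pieces, with an invariant choice of a non-empty set of marked points in each. We require that every finitely generated elliptic subgroup of the stabilizer of a piece fix a marked point. Let $\Gamma(\mathcal R)$ be generated by $M_{<s}$ and the elements $x^{-1}x'$, where $xo,x'o$ are marked points of one piece.

A *cocycle* on a piece is a function $\kappa(x,x')$ of such pairs, with values in a group containing $M_{<s}$, such that
$$\kappa(x,x')\kappa(x',x'')=\kappa(x,x''),\qquad\kappa(hx,hx')=\kappa(x,x'),\qquad\kappa(x,x\gamma)=\gamma$$
for $h$ in the stabilizer and $\gamma\in M_{<s}$. The *standard* cocycle is $x^{-1}x'$.

**Lemma 3.2.** *$\Gamma(\mathcal R)$ is a floor. Cocycles on representatives of the orbits of pieces, with values in a common group, define a homomorphism $x^{-1}x'\mapsto\kappa(x,x')$ on $\Gamma(\mathcal R)$ that fixes $M_{<s}$.*

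*Proof.* A word in the generators traces a path. Merging consecutive steps in the same piece turns it into a geodesic, cut at marked points into its maximal arcs in pieces. This does not change the product of the cocycle values, so the homomorphism is well defined.

An overlap carries a piece that occurs in such geodesics to another one. So it carries a point of $\Gamma o$ into $\Gamma o$, which gives (C1). At a point of $Y_s(\Gamma)\setminus\Gamma o$ all directions lie in one piece. Hence every elliptic tuple fixes a point of $\Gamma o$, which gives (C2). ∎

Let $A$ be separable and put $\hat A=\langle A_s,M_{<s}\rangle$. A definable set $X$ of tuples is *$(A,s)$-invariant* if every isomorphism between floors containing $\hat A$ that fixes $\hat A$ pointwise sends tuples in $X$ to tuples in $X$.

**Proposition 3.3.** *Let $X$ be $(A,s)$-invariant and contain a tuple $b$ from $M_s$. Then $X$ contains a tuple from some $\Gamma(\mathcal R)$, where $\mathcal R$ consists of the translates of $Y_s(A)$ (if it is non-degenerate) and of finitely many periodic lines, surface pieces and free arcs.*

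*Proof. Step 1: reduction to finitely many conditions.* Take a countable $N\prec(M,M_s)$ that contains $s$, $b$ and a frame of $A$. By Lemma 2.6, $B=N\cap M_s$ is a frame with the groups $K=E_s$. Consider the following conditions on a map $h:B\to M_s$.

(a) $h$ is a homomorphism that preserves $|\cdot|_s$ and fixes every element of $B$ that lies in $A$, in $M_{<s}$, or in some $K$.

(b) Let $x,y\in B$ with $[o,xo]$ a non-periodic arc. Fix $\varepsilon<|x|_s/10$ so that the set $\Lambda$ of all $g$ for which $[o,xo]$ lies within $2\varepsilon$ of $g[o,yo]$ is a finite subset of $B$. This is possible by Lemma 1.1(2) and (F1). We require that every $g$ for which $[1,h(x)]$ lies within $\varepsilon s$ of $g[1,h(y)]$ in $M$ belong to $h(\Lambda)$.

Such an $h$ induces an isometry $Y_s(B)\to Y_s(hB)$ that carries traces to traces. By (b), the image of a non-periodic arc is non-periodic, and $hB$ satisfies (F1). By Lemmas 2.7 and 2.3, $h$ extends to an isomorphism of floors that fixes $\hat A$. So $h(b)\in X$.

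These are countably many definable conditions, so by saturation finitely many of them already imply $h(b)\in X$. Take a finite symmetric set $\Phi\ni1$ in $B$ that contains $b$ and all the elements involved. For each instance of (b), include $\Lambda$ and the elements $gy$, $x^{-1}g$, $x^{-1}gy$ for $g\in\Lambda$. Let $\eta>0$ be small.

*Step 2: construction of $h$ on $\Phi$.* Let $\Delta$ be the convex hull of $\Phi o$. Apply (R4) to the partial isometries of $\Delta$ given by $\Phi$, removing a finite set $\Sigma$ that includes $\Phi o$ and the branch points.

Consider one family of intervals $I_j$. Join $j$ to $k$ for each $g\in\Phi$ such that $gI_j$ overlaps $I_k$. Choose $u_j\in M_s$ so that $u_kgu_j^{-1}=1$ along a spanning tree. Let $H$ be generated by all the elements $u_kgu_j^{-1}$, and put $Z=\bigcup_jHu_j\bar I_j$. For a family of the first kind, $Z$ is an arc fixed by $H$. For one of the second kind, $Z$ is indecomposable. This follows from the density of orbits, together with the fact that the germ at an end of an interval is carried to an interior germ, since otherwise nearby orbits would be finite.

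Mark the $H$-orbits of the finitely many points of the sets $u_j(\bar I_j\cap\Phi\Sigma)$. In the first kind these are the two endpoints. We construct an $H$-invariant cocycle on the marked points.

If $Z$ lies in a translate of $Y_s(A)$, in a periodic line, or in a surface piece, put that piece into $\mathcal R$, with this order of preference. Mark all its points and use the standard cocycle.

Otherwise let $F$ be the pointwise stabilizer of $Z$, and enlarge $H$ to contain it. We find a cocompact simplicial $H$-tree $T$ with edge stabilizers $F$, an equivariant 1-Lipschitz map $f:T\to Z$, and an equivariant lift of the marked points that changes any prescribed finite set of distances as little as we wish. If $Z$ is an arc, take $T=Z$.

If $Z$ is indecomposable, take the Grushko decomposition of $H/F$ relative to the stabilizers of the marked points. Its factors $H_i$ are elliptic. Otherwise, by (R1) and Lemma 1.1(2), $Z$ would overlap a periodic line or a surface piece, and so lie in it. At each orbit of marked points with trivial stabilizer attach a new free factor $\mathbb Z/2$ that fixes a representative, and apply (R2) to the resulting graph of actions. Each marked point is now the fixed point of a non-trivial element of a conjugate of a factor, so it has a canonical lift. Distances between lifts converge, since they are halves of translation lengths. Let $T$ be the convex hull of the lifts of the marked points of $Z$, and compose the map with the projection to $Z$.

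For each orbit of edges $[v,v']$ of $T$ with $f(v)\ne f(v')$, use Lemma 1.3(1) to choose $x,x'$ that represent $f(v),f(v')$, such that $z=x^{-1}x'$ centralizes $x^{-1}Fx$. By Lemma 1.3(2) choose $w$ in the same centralizer, with $|w|_s=|z|_s$, such that $[o,wo]$ is a free arc that overlaps no translate of $Y_s(A)$ or of the free arcs chosen earlier. A free arc overlaps no indecomposable tree. Add it to $\mathcal R$, with its endpoints marked. Replacing each $z$ by its $w$ along paths in $T$ defines the cocycle for this family.

For $x,x'\in M_s$ that represent points of $\Delta\cap\Phi\Sigma$, let $\kappa(x,x')$ be the product of these cocycles along $[xo,x'o]$, transported by the $u_j$. If $x,x',g,gx,gx'\in\Phi$, subdividing at $\Sigma\cup g^{-1}\Sigma$ shows that $\kappa(gx,gx')=\kappa(x,x')$. Hence $h(g)=\kappa(1,g)\in\Gamma(\mathcal R)$ is multiplicative on $\Phi$. It fixes the elements listed in (a), and we can arrange that $|h(g)|_s\le|g|_s+\eta$.

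By Lemma 3.2 there is a homomorphism $\pi:\Gamma(\mathcal R)\to M_s$ that sends each $w$ to its $z$ and is standard on the other pieces. It satisfies $\pi h=\mathrm{id}$ on $\Phi$, is injective on stabilizers of pieces, and induces a 1-Lipschitz map of trees. In particular $|h(g)|_s\ge|g|_s$. So the chosen instances of (a) hold.

*Step 3: verification of (b).* Let $[o,h(x)o]$ lie within $\varepsilon$ of $g'[o,h(y)o]$. By Lemma 3.2, $g'\in\Gamma(\mathcal R)$. On $[o,h(x)o]$ and on $[o,h(y)o]$ the map $\pi$ changes distances by at most $\eta$. So $g=\pi(g')\in\Lambda$.

Both $g'[o,h(y)o]$ and $h(g)[o,h(y)o]$ contain the middle third $J$ of $[o,h(x)o]$. Therefore $k=g'h(g)^{-1}\in\ker\pi$ moves each point of $J$ by at most $\eta$. If $k$ were hyperbolic, a power of it would move a point of $J$ to a point of $J$ at distance greater than $\eta$, and $\pi$ would identify the two. So $k$ fixes a subarc of $J$. It therefore stabilizes a piece, and $k=1$. ∎

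**Proposition 3.4.** *An $(A,s)$-invariant set that contains a tuple from $M_s$ contains a tuple from $\hat A$.*

*Proof.* Take $b\in X$ from $\Gamma(\mathcal R)$, as in Proposition 3.3. On $Y_s(A)$ it suffices to mark $A_so$ and finitely many further orbits. We first remove those.

Let $p$ be such an extra point, with stabilizer $F$ in $A_s$. By (C2), each finitely generated subgroup of $F$ fixes an arc from $p$ to $A_so$. This arc is not periodic, because periodic lines in $Y_s(A)$ lie in $A_so$. So $F$ is finite, and after translating $p$ it is the pointwise stabilizer of the non-periodic arc $[o,p]$. Write $p=xo$ with $x$ centralizing $F$.

Let $\Gamma'$ be the floor obtained by unmarking the orbit of $p$. By Lemma 3.2,
$$\Gamma(\mathcal R)=\langle\Gamma',x\mid[x,F]=1\rangle.$$
Adding instead a new free arc $[o,wo]$ with stabilizer $F$, as in Lemma 1.3, gives a floor with the same presentation. By invariance we may replace $x$ by $w$. So we may assume that only $A_so$ is marked on $Y_s(A)$. Mark all points of the other pieces.

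Let $Z$ be one of the other pieces, $H$ its stabilizer, and $\widetilde Z=\{x\in M_s:xo\in Z\}$. Suppose that $\alpha\in\operatorname{Aut}H$, and that $\beta$ is a bijection of $\widetilde Z$ with $\beta(hx\gamma)=\alpha(h)\beta(x)\gamma$ for $h\in H$, $\gamma\in M_{<s}$. The cocycle $\beta(x)^{-1}\beta(x')$ then gives an automorphism of $\Gamma(\mathcal R)$ that fixes $\hat A$. We can make $\beta$ carry any finite subset of $\widetilde Z$ to a set of arbitrarily small diameter, as follows.

- For a free arc, represent its points by elements that centralize $H$, and permute the points.
- For a periodic line, use Lemma 1.2.
- For a surface piece, take $\alpha$ from (R3). Suppose that it restricts to conjugation by $k$ on the stabilizer $H_p$ of $p=xo$. On $HxM_{<s}$ put $\beta(hx\gamma)=\alpha(h)kx'\gamma$. If $H_p\ne F$, take $x'=x$. Then $kp$ is close to $y$ once $\alpha$ shortens an element of $H_p\setminus F$. If $H_p=F$, take $x'=wx$, where $w$ centralizes $F$ and moves $p$ within its dense $H$-orbit so that $kwp$ is close to $y$.

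Now $b$ is a fixed tuple of words over $\hat A$ in finitely many elements $x^{-1}x'$ that come from these pieces. We can make those elements shorter than $\varepsilon s$, for every standard $\varepsilon>0$, while staying in $X$. Since $X$ is definable, we can take them in $M_{<s}$. ∎

**Theorem 3.5.** *Every floor, and also $M_0$, is an elementary $\mathcal L$-substructure of $M$.*

*Proof.* Suppose that formulas with at most $n$ quantifiers are absolute for all floors at all scales. Let $\varphi(y)$ be such a formula that has a solution, with parameters in a floor $B$ of scale $s$. Choose a separable $A\subset B$ that contains the parameters. The solution set is $(A,t)$-invariant for every infinite $t$.

If a shortest solution had length $t\gg s$, Proposition 3.4 would give one in $M_{<t}$. So there is a solution in $M_s$, and Proposition 3.4 gives one in $\hat A\subset B$. This is the inductive step. The same argument with shortest solutions applies to $M_0$. ∎

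## §4. Definable Sets over Closed Subgroups

A closed subgroup may have an infinite descending sequence of scales, so Proposition 3.4 cannot simply be iterated. We first obtain termination for equations. A *system* is a condition $\Sigma\wedge\neg\Pi$, where $\Sigma$ is a finite set of equations and $\Pi$ is a positive existential formula in the language of groups.

**Proposition 4.1.** *Let $A$ be closed. Suppose that $\Sigma$ has coefficients in $A_r$ and $\Pi$ has coefficients in $A$. If $\Sigma\wedge\neg\Pi$ has a solution in $M$, it has one in $A_r$.*

*Proof.* We may assume that $A$ is separable. We run the proof twice, first without $\Pi$. On the second run we therefore know that positive existential formulas are absolute for closed subgroups.

*Step 1. If $\Sigma$ has coefficients in $A_s$, there is a solution in $M_s$.* Without $\Pi$ this is Theorem 3.5. In general take a frame $A\cap N$ of $A$, with $N$ containing $s$ and all the coefficients. By saturation choose $t\gg s$ such that $N\cap M_t=N\cap M_s$. We claim that each tuple in $M_t$ that satisfies $\Pi$ also satisfies a formula over $N\cap M_s$ that implies $\Pi$.

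The witnesses for $\Pi$ can be taken in $\langle A,M_t\rangle$. By Lemma 2.3 and Proposition 2.5, this group is presented by the multiplication tables of $A\cap N$, of $M_t$, and of the groups $K$. Finitely many table entries imply the required equations. In those entries replace each element outside $A\cap N$ by a variable, and call the variable small if its value lies in $M_t$. The entries from $M_t$ involve only small variables and constants in $N\cap M_s$.

Each remaining variable belongs to a single $K\subset E$. If this $K$ has small variables, then $\tau(E)=O(s)$. Fix the coset of each of its variables modulo the group $E^{(\nu)}$ of $\nu$-th powers, so that its equations become linear. The values of its small variables that extend to solutions form a coset of a subgroup of a power of $E^{(\nu)}$, and that subgroup is given by a formula over $E_\tau$. The coset is defined over $N$ and meets $M_t$, so it has a point in $N\cap M_s$. It is therefore given by a formula over $N\cap M_s$. Conjoining these conditions and quantifying the auxiliary variables proves the claim.

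By saturation, finitely many such formulas cover all solutions of $\Pi$ of length at most $t$. Let $\Pi'$ be their disjunction. Then $\Sigma\wedge\neg\Pi'$ is solvable, so by Theorem 3.5 it has a solution in $M_s$. That solution satisfies $\neg\Pi$.

*Step 2. Induction.* After adding variables, each equation is a cyclic word with at most three occurrences of variables. Call it a triangle if it has three. We use induction on the number of triangles, and then on the number of variables. If some solution has a coordinate in $A_r$, we substitute it and use induction.

Form a graph whose vertices are the two ends of each variable. It has an edge for each pair of cyclically consecutive occurrences in an equation, labeled by the coefficient between them. A substitution $y\mapsto aya'$ with $a,a'\in A_r$ multiplies the labels at the two ends of $y$. By such substitutions and (C2), arrange that in each component the labels on a spanning tree are trivial and the others form a tight tuple. Let $s$ be the largest length of a label.

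By Step 1 there is a solution in $M_s$, and we are done if $s$ is finite. Otherwise the solution set is $(A,s)$-invariant. Indeed, by Lemma 2.3 an isomorphism of floors $B\to B'$ over $\hat A$ extends to an isomorphism $\langle A,B\rangle\to\langle A,B'\rangle$ of closed groups over $A$. So Proposition 3.4 gives a solution in
$$\hat A=A_s*_{A_{<s}}M_{<s},$$
and we may assume that none of its coordinates lies in $A_s$.

Write the coordinates in reduced form and replace each syllable from $M_{<s}$ by a new variable. In the Bass–Serre tree each equation gives a geodesic bigon or triangle. So it follows from equations over $A_{<s}$ in the new variables. These have two occurrences each, except for one new triangle for each old triangle whose center is a vertex of type $M_{<s}$.

Suppose that the number of triangles does not drop. Then at every corner of every equation the two sides share their first edge. Removing the outer $A_s$-syllables of the coordinates is therefore a substitution that moves all labels into $A_{<s}$. This conjugates a tight tuple of length $s$ into $M_{<s}$, which is impossible. So the number drops, and induction applies. ∎

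**Corollary 4.2.** *If a system over a closed group $A$ has a solution in $M_r$, it has one in $A_r$.*

*Proof.* By Lemma 2.3, its equations follow from equations over $A_r$ that the given solution satisfies. ∎

**Theorem 4.3.** *Every closed subgroup is an elementary $\mathcal L$-substructure of $M$.*

*Proof.* Suppose that formulas with at most $n$ quantifiers are absolute for closed subgroups. Let $\varphi(y)$ be such a formula over a separable group $A$. Assume, for a contradiction, that it has a solution in $M$ but none in $A$.

*Step 1: states.* A *state* is a non-empty set
$$X=\{w(z):|z|\le r,\ \varphi(w(z))\},$$
where $w$ is a tuple of words over $A$ and $r$ is infinite. We require that some frame of $A$ contain the coefficients of $\varphi$ and $w$, and no element of scale $r$. There is a state $X_0$ with $w(z)=z$.

*If $t=O(r)$ and $\varphi(w(z))$ holds for some $z$ in $\langle A_r,M_t\rangle$, then $X$ contains a state with $r'\ll t$.*

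Indeed, $t$ is infinite, since $A$ contains no solution. By Lemma 2.3 and induction, formulas over $A$ with at most $n$ quantifiers define $(A,t)$-invariant sets. So by Proposition 3.4 we may take $z=v(z')$, with $v$ a tuple of words over $A_r$ and $z'$ in $M_{<t}$.

Apply Lemma 1.2 to each group $K$ of the frame that has elements of scale $r$. By Proposition 2.5 and Lemma 2.3, this gives an automorphism of the closed group $\langle A,M_{<r}\rangle$ that fixes the frame and $M_{<r}$. It preserves $\varphi(w(z))$, and we can make it shorten the coefficients of $v$ to total length below $r/2$. Now take $w'=w\circ v$, and choose $r'$ with $|z'|\ll r'\ll t$ outside the countably many scales of a suitable frame.

*Step 2: a chain of states.* We construct $X_0\supset X_1\supset\cdots$ with $r_0\gg r_1\gg\cdots$. Fix countably many definable sets that exhaust the tuples in $A$. A *scheme* consists of one of these sets $U$, a natural number $j$, and a tuple of words $v(a,z)$ and a system $\Theta(a,z,d)$ without coefficients. A pair $(b,d)$ *fits* the scheme if for some $a\in U$:

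1. $b=v(a,z)$ for some $z$ with $|z|\le r_{j+1}$ and $\Theta(a,z,d)$;
2. every $z$ with $|z|\le r_j$ and $\Theta(a,z,d)$ satisfies $\varphi(v(a,z))$.

This is a definable condition, and there are countably many schemes. Assign one to each stage $k\ge1$, with $j<k$, so that every scheme is assigned. At stage $0$, and at any stage where no pair with $b\in X_k$ and $|d|\le r_k$ fits, apply Step 1 with $t=r_k$.

Otherwise choose such a pair with $t=|d|$ least. Write $b=w_k(z_k)$ with $|z_k|\le r_k$, and take $a,z$ as in (1) and (2). Consider the system
$$\Theta(a,z,d)\wedge v(a,z)=w_k(z_k).$$
Corollary 4.2, applied to the unknown $z$ and the group $\langle A,M_{r_k}\rangle$, lets us take $z=v'(z')$, with $v'$ over $A_{r_{j+1}}$ and $z'$ in $M_{r_k}$. Apply it again to the unknowns $z',z_k$ and the group $\langle A,M_t\rangle$. We get a solution with $z',z_k$ in $\langle A_{r_k},M_t\rangle$. Then $|v'(z')|\le r_j$, so $\varphi(w_k(z_k))$ holds by (2). Step 1 gives $X_{k+1}$ with $r_{k+1}\ll t$.

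By saturation there is $b\in\bigcap_kX_k$. Put $W=\bigcap_kM_{r_k}$. By construction, $(b,d)$ fits no scheme for any tuple $d$ in $W$. We shall contradict this.

*Step 3: the group $B=\bigcap_k\langle A,M_{r_k}\rangle$ is closed.* It contains $b$ and $W$, and it satisfies (C1). By uniqueness of normal forms, $B=A*_{A_{r_k}}B_{r_k}$ for every $k$.

Apply Lemma 2.2 to a tuple $u$ with these splittings in turn. Either we reach a tight conjugate, or we find $g_0\in B_{|u|}$ and $g_{k+1}\in B_{r_k}$ such that $g_0\cdots g_k$ conjugates $u$ into $M_{r_k}$, with all $g_k$ of length $O(|u|)$. In the second case we may assume that $u$ does not lie in the closed group $W$. Saturation gives $g\in\bigcap_kg_0\cdots g_kM_{r_k}$. Then $g\in B_{|u|}$ conjugates $u$ into $W$. This proves (C2).

*Step 4: maps that preserve $\varphi(b)$.* Take a countable $N\prec(M,A,B)$ that contains $b$, the $r_k$, and a frame of $A$ with the coefficients of $\varphi$. Put $A'=A\cap N$ and $B'=B\cap N$. At scales $s$ with $M_s\not\subset W$, the tree $Y_s(B)$ is covered by translates of $Y_s(A)$. So in the frame $B'$ we can choose each $K$ either inside $W$ or equal to a member of the frame $A'$.

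Let $f:B'\to M$ be an injective homomorphism that

- fixes $A'$ and $B'\cap W$ pointwise;
- satisfies $|f(x)|\le r_k$ for $x\in B'_{r_{k+1}}$;
- sends non-conjugate pairs to non-conjugate pairs.

We check the hypotheses of Lemma 2.7. Let $x\in B'\setminus W$ have length $s$. Write $x=u_0a_1u_1\cdots a_qu_q$, with $a_i\in A'$ of scale $s$, with $u_i\in B'_{<s}$, and with the inner $u_i$ outside $A$. Then $f(u_i)\in M_{<s}$.

Suppose that the path of $f(x)$ folds at some $f(u_i)$. By (F1), $f(u_i)$ lies in $A'$, or in a set $aEa'$ with $a,a'\in A'_s$ and $E_s\subset A$. By injectivity so does $u_i$, and hence $u_i\in A$, which is false. So $|f(x)|_s=|x|_s$.

At scales inside $W$, condition (F1) for $fB'$ is the same as for $B'$. At other scales, each arc of $T_s(fB')$ is covered by finitely many $f(B'_s)$-translates of $T_s(A')$. So every periodic line that overlaps it is a trace.

Suppose that $T_s(fB')\cap gT_s(fB')$ contains a non-periodic arc. Subdivide the arc according to both coverings. If one of the subarcs is non-periodic, then $g\in fB'$ by (F1) for $A'$. Otherwise $g$ carries two distinct traces to two traces. So it conjugates a pair of loxodromic elements of $fB'$, lying in distinct groups $E$, to another such pair. The preimages of these pairs are conjugate. By Proposition 4.1 and elementarity they are conjugate by some $g'\in B'$. Now $f(g')^{-1}g$ centralizes the first pair, so it lies in the finite normal subgroup of either of its two groups $E$. That subgroup lies in $fB'$. So $g\in fB'$.

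By Lemma 2.7 and induction, $\varphi(f(b))$ holds.

*Step 5: the contradiction.* By saturation, finitely many of the conditions on $f$ imply $\varphi(f(b))$. Choose $j$ larger than every $k$ that occurs in them. Write each element $x$ involved as a word in elements of $A'$ of length $O(|x|)$ and in a tuple $z$ from $B'_{r_{j+2}}$. Let $d$ list the elements of $W$ that are involved.

The length conditions hold automatically when $z$ is replaced by any tuple of length at most $r_j$. The other conditions form a system $\Theta(a,z,d)$ with $a$ in $A$. So $(b,d)$ fits a scheme, contrary to Step 2. ∎

## §5. Stability

Let $(c_i)_{i\in\mathbb Q}$ be a sequence of finite tuples in $M$, indiscernible in the expanded language. Let $A^0$ be the group of the Skolem hull of $\{c_i:i<0\text{ or }i>3\}$. For $\alpha=1,2$, let $A^\alpha$ be the group of the hull obtained by adding $c_\alpha$.

We write elements of $A^\alpha$ as terms $a(c_\alpha)$ over the base hull. Given finitely many terms, $c_-$ and $c_+$ denote members of the sequence with indices just below $0$ and just above $3$, closer to $[0,3]$ than the indices of all the parameters. If $a(c_1)=a'(c_2)$, then $a(c_1)=a'(c_+)$. So $A^1\cap A^2=A^0$.

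Fix an automorphism $\sigma$ of $M$ over the base hull with $\sigma c_1=c_2$. By Lemma 2.6, with $B=M$ and $K=E$, all three groups are frames. Choose $\mathcal K^1\supset\mathcal K^0$ and $\mathcal K^2=\sigma\mathcal K^1$. If $E(c_1)$ is conjugate to $E'(c_2)$, it is conjugate to $E'(c_+)$. So the only conjugacy classes common to the two families are those of $\mathcal K^0$.

**Lemma 5.1.** *The frames $A^1$ and $A^2$ are joined.*

*Proof.* If $a(c_1)$ and $a'(c_2)$ both have scale $s$, then by indiscernibility so do all the $a(c_i)$ and $a'(c_j)$ in the relevant range of indices. Distances in $Y_s$ between terms in $c_i,c_j$ are then the same for all $i<j$.

(J1) Suppose first that $s$ is a scale of both frames. Shrink the common arc to a non-periodic arc $I(c_1)$ with endpoints in $A^1_so$. By Lemma 1.1(2), $g$ is a term $g(c_1,c_2)$. For all $i<j$, the element $g(c_i,c_j)^{-1}$ carries $I(c_i)$ to one and the same position in a segment that depends only on $c_j$. Hence
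$$g'=g(c_1,c_+)\,g(c_-,c_+)^{-1}g(c_-,c_2)\in A^1A^2$$
agrees with $g$ on $g^{-1}I(c_1)$. By (F1), $gg'^{-1}\in A^1$.

Otherwise one of the two trees is a union of lines through a point, so the trees share two lines. Then $g$ conjugates a pair $x'(c_2)$ with finite centralizer to a pair $x(c_1)$. Both pairs are conjugate to $x'(c_+)$. The finitely many conjugators lie in $A^2$ and $A^1$ respectively, so $g\in A^1A^2$.

(J2) If $a(c_1)a'(c_2)\in K$, then $a(c_1)a'(c_+)\in K\cap A^1$, and the remaining factor lies in $K\cap A^2$.

(J3) We may assume that $a(c_1)$ and $a'(c_2)$ have scale $s$. The segments $[o,a(c_i)o]$ and $[o,a'(c_j)o]$ share the same length for all $i<j$. So the median equals that of $o,a(c_-)o,a'(c_+)o$.

(J4) Let $q(\bar c)$ be a term in an increasing block of the sequence. We first find $p\in A^0$ with the following property.

$(*)$ *If $x\in A^0$ and a term $\rho$ satisfy $d(x,q(\bar c))=O(\max_{c_i\in\bar c}\rho(c_i))$ for blocks in $[0,3]$, then $d(x,p)=O(\rho(c_\alpha))$.*

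For three successive blocks let $d_{12},d_{23},d_{13}$ be the distances between the values of $q$. By indiscernibility, either always $d_{13}\le2d_{12}$ or always $d_{13}\le2d_{23}$. Let $p$ be the value of $q$ on a fixed block just above $3$ in the first case, and just below $0$ in the second. For any blocks $\bar c<\bar c'$ in $[0,3]$ we get
$$d(x,p)=O\bigl(d(x,q(\bar c))+d(x,q(\bar c'))\bigr).$$
The sequence $\rho(c_i)$ is monotone on $[0,3]$. Taking both blocks on the side of $\alpha$ where it is at most $\rho(c_\alpha)$ proves $(*)$.

Now let $a=a(c_\alpha)$ and $C$ be given. For $x$ and $x'=x'(c_\alpha)$ as in (J4), put $\rho(c_i)=d(x,x'(c_i))+\tau(C(c_i))$. It suffices to find $q$, depending only on $a$ and $C$, that satisfies the hypothesis of $(*)$. If $C=M_0$, take $q=a$.

In the other cases we use a consequence of Lemma 1.1. Suppose that a tuple generates more than $\nu$ elements and lies in no group $E$. Then it fixes no arc at any scale. So every point that it moves by $O(\rho)$ is within $O(\rho)$ of a chosen point of least displacement.

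Let $C=E$, and let $y_i$ generate the $\nu$-th powers in $a(c_i)E(c_i)a(c_i)^{-1}$. It moves $x$ by $O(\rho(c_i))$. If these groups are distinct, let $q$ be a point of least displacement of $(y_i,y_j)$. If they coincide, then $aEa^{-1}$ is defined over the base hull, so $E\in\mathcal K^0$ and $a\in A^0E$.

Let $C=A^0$. We may assume that $a\notin A^0$, so the $a(c_i)$ are distinct. The elements $a(c_i)a(c_j)^{-1}$ move $x$ by at most $\rho(c_i)+\rho(c_j)$. Consider those that come from a block of $\nu+3$ indices. If they lie in no group $E$, let $q$ be their point of least displacement. Otherwise blocks that differ in one index give the same $E$. So this $E$ is defined over the base hull, and $a\in Ea(c_+)\subset A^0KA^0$ for some $K\in\mathcal K^0$. ∎

Let $\mathcal S$ be the structure on $S$ given by the relations $s_1\cdots s_k=1$, for all $k$, and by the further relations in $\mathcal L$.

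**Theorem 5.2.** *Let $(G,S)$ be admissible. Then the $\mathcal L$-structure $G$ is stable if and only if $\mathcal S$ is stable.*

*Proof.* The structure $\mathcal S$ is definable in $G$, which gives one direction. Suppose that $\mathcal S$ is stable and $G$ is not. Then there are a formula $\varphi$ and a sequence as above such that $\varphi(c_i,c_j)$ holds exactly when $i<j$.

Let $D$ be the closure of the joined frames $A^1,A^2$. By Proposition 2.5 and Theorem 4.3 it is an elementary substructure. We construct an automorphism of $D$ that equals $\sigma$ on $A^1$ and $\sigma^{-1}$ on $A^2$. By the presentation of $D$, it suffices to extend this exchange to each $K$. On members of $\mathcal K^1\setminus\mathcal K^0$ use $\sigma$, and on their images use $\sigma^{-1}$.

For $K=M_0$, consider the elements of $S$ in the hull of the base and $c_i$, enumerated by terms, for $i\in[0,3]$. These enumerations form an indiscernible sequence in a stable structure, hence an indiscernible set. So the exchange is a partial elementary map of $\mathcal S^M$, and it extends to an automorphism. This induces an $\mathcal L$-automorphism of $M_0$. It is the required one, because $A^\alpha\cap M_0$ is generated by $A^\alpha\cap S^M$.

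For $K=E\in\mathcal K^0$, let $Z^\alpha=\lambda(E\cap A^\alpha)$ be the integers of the corresponding hull. Since $n(c_1)-n(c_+)\in V$ for every integer term $n$, we have $Z^1=Z^0\oplus V_1$ for a subspace $V_1\subset V$. The sum $Z^0\oplus V_1\oplus\sigma V_1$ is direct. The divisible group $V_1\oplus\sigma V_1$ has a complement in ${}^*\mathbb Z$ that contains $Z^0$. Let $1+\mu$ fix this complement and exchange $V_1$ and $\sigma V_1$ by $\sigma^{\pm1}$. Then $\theta_\mu$ is the required automorphism of $E$.

We have an $\mathcal L$-automorphism of $D$ that exchanges $c_1$ and $c_2$. So $\varphi(c_1,c_2)$ implies $\varphi(c_2,c_1)$, a contradiction. ∎

**Theorem 5.3.** *Let $G$ be hyperbolic relative to $P_1,\dots,P_n$ in the sense of [Os1]. Then $(G,P_1,\dots,P_n)$ is stable if and only if every $P_i$ is stable. In particular, a group that is hyperbolic relative to stable subgroups is stable.*

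*Proof.* One direction is clear. Assume that the $P_i$ are stable. Let $S$ be the union of the $P_i$ with a finite symmetric relative generating set containing $1$, and put predicates for the $P_i$ in $\mathcal L$. The Cayley graph is hyperbolic, and the action is acylindrical [Os2, Proposition 5.2].

By [Os1, Lemma 2.27], the isolated peripheral components of cycles of length $k$ take only finitely many values. Consider a relation of length $k\ge3$ over $S$. If two of its letters lie in the same $P_i$, and are adjacent or joined by a subword that represents an element of $P_i$, then the relation follows from shorter ones and multiplication in $P_i$. Otherwise it belongs to a finite list. By induction on $k$, $\mathcal S$ is interpretable, with parameters, in the disjoint union of the $P_i$ and a finite set. So it is stable.

It remains to prove (T). By saturation it suffices to show that two tuples in $M_0$ that enumerate finite subgroups, and are conjugate in $M$, are conjugate in $M_0$. Let $N\prec M$ be countable and contain the finite lists above. The same induction shows that $M_0$ is the tree product of $N$ with the groups $P_i^M$, amalgamated along $P_i^M\cap N$.

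Let $F$ and $g^{-1}Fg$ be finite subgroups of $M_0$, with $|g|$ infinite. The conjugates $v^{-1}Fv$, for $v$ on a geodesic $[1,g]$, all lie in one ball of finite radius. Each finite subgroup of that ball is conjugate in $M_0$ into a vertex group. By saturation, for subgroups of order $|F|$ the conjugator can be taken of length at most some standard $R$.

Suppose that $F$ is not conjugate in $M_0$ into $N$. Then it fixes a unique vertex $hP_i^M$ of the Bass–Serre tree. Every $v\in[1,g]$ of finite length is therefore within $R$ of the coset $hP_i^M$. This is impossible, since the coset has diameter $1$. So $F$, and likewise $g^{-1}Fg$, is conjugate in $M_0$ into $N$. Tuples of $N$ that are conjugate in $M$ are conjugate in $N$. This proves (T), and Theorem 5.2 applies. ∎

The converse direction of Theorem 5.3 uses the predicates, and we do not claim it for the pure group in general. It does hold in the following case, which includes all lattices in simple Lie groups of rank one with finite center.

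**Corollary 5.4.** *A group that is hyperbolic relative to finitely generated virtually nilpotent subgroups is stable if and only if these subgroups are virtually abelian.*

*Proof.* Virtually abelian groups are interpretable in modules, so they are stable. Suppose that some $P_i$ is not virtually abelian. Take $z\ne1$ central in a torsion-free nilpotent subgroup of finite index. By almost malnormality, the definable group $C_G(z)$ is a subgroup of finite index in $P_i$. A finitely generated virtually solvable group that is not virtually abelian interprets the ring of integers [No], so $G$ is unstable. ∎

*Remark.* Condition (T) cannot be omitted from Theorem 5.2. Take the free product of Klein four-groups $\langle x_{ij},y_{ij}\rangle$, for $0\le i<j$. Add stable letters that conjugate $x_{ij}$ to $x_{i,j+1}$, and $y_{ij}$ to $y_{i+1,j}$ when $i+1<j$. Let $S$ consist of the four-groups and the stable letters with their inverses. The Cayley graph is quasi-isometric to the Bass–Serre tree, and the action is acylindrical. A relation of length $k$ follows from boundedly many defining relations, and each non-trivial generator occurs in boundedly many of those. So $\mathcal S$ is definable in a structure of bounded degree, and is stable. However, $x_{i,i+1}$ commutes with a conjugate of $y_{0j}$ exactly when $i<j$, so the group is unstable.
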